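\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\Col}{Col}

\title{Force weak square without a Souslin tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schimmerling asked whether the GCH and the weak square principle $\square^*_\lambda$, for a singular cardinal $\lambda$, imply that there is a $\lambda^+$-Souslin tree. I show that they do not. Relative to infinitely many supercompact cardinals, it is consistent that the GCH and $\square^*_{\aleph_\omega}$ hold and that there is no $\aleph_{\omega+1}$-Souslin tree. The method also applies to singular limits of indestructibly supercompact cardinals, of any cofinality. There it kills the tree property softly: a special Aronszajn tree appears, but no Souslin tree does.
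\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Large cardinals can remove the Souslin trees at the successor of a singular cardinal by removing all of the Aronszajn trees. Magidor and Shelah proved that $\lambda^+$ has the tree property when $\lambda$ is a singular limit of strongly compact cardinals, and that $\aleph_{\omega+1}$ can have it too [Magidor/Shelah]. In the other direction, the GCH and Jensen's principle $\square_\lambda$ produce a $\lambda^+$-Souslin tree. Between the two lies the weak square $\square^*_\lambda$, which is equivalent to the existence of a special $\lambda^+$-Aronszajn tree [Jensen]. In 2005, Schimmerling asked whether the GCH and $\square^*_\lambda$ already produce a Souslin tree when $\lambda$ is singular, and in particular when $\lambda=\aleph_\omega$ [Schimmerling]. The main theorem of this paper says that the answer is no.

The aim is in the spirit of Carmody's work on killing large cardinals softly [Carmody]. She makes a cardinal lose one degree of a property and keep the lower degrees. The witness to the loss is added by closed initial segments. A descending sequence of conditions passes its limit stages by following a guiding club, and the embeddings which are meant to survive are lifted below a master condition. Here the tree property is the property to be lost, and the absence of Souslin trees is the property to be kept. The forcing first adds a weak square sequence, and then adds a large antichain to one Aronszajn tree after another. Guided sequences of conditions form a directed closed forcing, through which supercompactness embeddings lift. The ultrafilters obtained from these embeddings at one stage then guide the forcing at the next stage.

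Section 2 has the definitions, the earlier results, and the statements of the main theorems.

Section 3 is about promises, which prevent a growing antichain from becoming maximal too soon. A $\delta$-complete ultrafilter can keep a promise through fewer than $\delta$ steps, but the promise has to survive longer sequences as well. So it must be passed to an ultrafilter of higher completeness, and then passed on again, without end. The theorem of that section says that such promises exist. This is the main new argument of the paper.

Section 4 defines the iteration and shows that it adds no $\lambda$-sequences. Section 5 obtains suitable ground models from supercompact cardinals.

Several ideas are borrowed. Restoring a destroyed large cardinal property by further forcing is due to Kunen [Kunen]. The forcing for weak square is a variant of the one in [Cummings/Foreman/Magidor], where threads are used for this purpose. For another use of an indestructible tree property to control all of the Aronszajn trees of an extension, see [Lambie-Hanson/L\"ucke]. Side conditions called promises go back to Shelah's method for specializing trees without adding reals [Shelah, Chapter V]. Confining the predecessors of high nodes to a bounded part of many levels is the first step of the argument in [Magidor/Shelah]. The ground model for $\aleph_\omega$ is that of [Magidor].

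\section{\textbf{Weak square and Souslin trees}}

This section begins with the notions in Schimmerling's question. For a regular cardinal $\mu$, a $\mu$-\textit{Aronszajn tree} is a tree of height $\mu$, with levels of size less than $\mu$, and with no cofinal branch. It is a $\mu$-\textit{Souslin tree} if it also has no antichain of size $\mu$. For a singular cardinal $\lambda$, the principle $\square^*_\lambda$ says that there is a sequence $\langle \cC_\alpha : \alpha<\lambda^+\rangle$ such that, for every limit ordinal $\alpha$,
\begin{enumerate}
\item[(W1)] $1\le|\cC_\alpha|\le\lambda$, and every $C\in\cC_\alpha$ is a club in $\alpha$ of order type less than $\lambda$;
\item[(W2)] if $C\in\cC_\alpha$ and $\beta<\alpha$ is a limit point of $C$, then $C\cap\beta\in\cC_\beta$.
\end{enumerate}
When $\alpha$ is zero or a successor, we take $\cC_\alpha=\emptyset$.

\begin{theorem}\label{main}
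If ZFC is consistent with infinitely many supercompact cardinals, then it is consistent that the GCH holds, $\square^*_{\aleph_\omega}$ holds, and there is no $\aleph_{\omega+1}$-Souslin tree.
\end{theorem}

The earlier work on this question pointed the other way. Assume the GCH, and let $\lambda$ be singular. Rinot obtained a $\lambda^+$-Souslin tree from $\square(\lambda^+)$ [Rinot]. Ben-David and Shelah obtained a $\lambda$-distributive $\lambda^+$-Aronszajn tree from $\square^*_\lambda$ [Ben-David/Shelah]. Such a tree is not special, so Theorem \ref{main} cannot be improved to say that all $\aleph_{\omega+1}$-Aronszajn trees are special. The closest result is the following, from [Brodsky/Rinot].

\begin{theorem} (Brodsky and Rinot) Assume the GCH. Suppose that $\lambda$ is singular, $\square^*_\lambda$ holds, and some stationary subset of $\{\alpha<\lambda^+ : \cof(\alpha)\ne\cof(\lambda)\}$ does not reflect. Then there is a $\lambda^+$-Souslin tree.
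\end{theorem}

Theorem \ref{main} shows that the last hypothesis cannot be dropped.

From now on, $\lambda$ is a singular strong limit cardinal. Let $\rho=\cof(\lambda)$ and $\mu=\lambda^+$, and let $\Delta$ be the set of regular cardinals $\delta$ with $\rho<\delta<\lambda$. The letter $\mu$ denotes the same ordinal even in extensions where it is collapsed. A forcing is $\delta$-\textit{closed} if descending sequences of length less than $\delta$ have lower bounds, and $\delta$-\textit{directed closed} if directed sets of size less than $\delta$ do. For an inner model $W$, a $\delta$-\textit{measure over} $W$ is an ultrafilter on $P(\mu)\cap W$ which contains no bounded set and is closed under intersections of sequences in $W$ of length less than $\delta$.

\begin{definition}
The cardinal $\lambda$ is \emph{resilient} if for every $\delta\in\Delta$ there is $\kappa\in\Delta$, with $\kappa\ge\delta$, such that the following holds. Whenever $V[H]$ is an extension by $\kappa$-directed closed forcing, some $\delta$-closed forcing in $V[H]$ adds a $\delta$-measure over $V[H]$.
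\end{definition}

Theorem \ref{main} will follow from the next theorem, once $\aleph_\omega$ has been made resilient.

\begin{theorem}\label{general}
Suppose that $\lambda$ is resilient, $2^\lambda=\mu$, and $2^\mu=\mu^+$. Then there is a forcing of size at most $\mu^+$ which has the $\mu^+$-chain condition, adds no $\lambda$-sequences of ordinals, and forces that $\square^*_\lambda$ holds and there is no $\mu$-Souslin tree.
\end{theorem}

\section{\textbf{Promises}}

This section is about a single $\mu$-Aronszajn tree $S$. It will be applied inside the intermediate models of the iteration. Write $S_\gamma$ for the $\gamma$th level of $S$, and $t|\gamma$ for the predecessor of $t$ on that level. Fix a function $\ind:S\to\lambda$ which is one-to-one on each level, and an increasing sequence of cardinals $\langle\lambda_n:n<\rho\rangle$ cofinal in $\lambda$.

We need a game. Suppose $N$ is a set, $\cK\subseteq P(N)$, and $\delta\in\Delta$. The game $G(N,\cK,\delta)$ has $\rho$ rounds. In each round, Cut partitions $N$ into fewer than $\delta$ pieces, and Choose picks one piece. Choose wins if the intersection of her pieces is in $\cK$.

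Assume throughout the section that we have a \textit{system of measures}. This consists of a forcing $\RR_\delta$ and an $\RR_\delta$-name $\dot U_\delta$, for each $\delta\in\Delta$, with the following properties.
\begin{enumerate}
\item[(R1)] The intersection of fewer than $\delta$ open dense subsets of $\RR_\delta$ is dense.
\item[(R2)] It is forced that $\dot U_\delta$ is a $\delta$-measure over the ground model.
\item[(R3)] Suppose $|N|<\lambda$, the function $h$ maps a subset of $\mu$ to $N$, and $r\Vdash\dom h\in\dot U_\delta$. Let $\cK$ be the family of $K\subseteq N$ such that some $r'\le r$ forces $h^{-1}[K]\in\dot U_\delta$. Then Choose has a winning strategy in $G(N,\cK,\delta)$.
\end{enumerate}

A node $t$ \textit{avoids} a set $a\subseteq S$ if no element of $a$ is below or equal to $t$. A tuple of nodes avoids $a$ if each of its entries does.

\begin{definition}
A \emph{label} is a triple $\ell=(\delta,r,z)$, where $\delta\in\Delta$, $r\in\RR_\delta$, and $z=\langle z_\alpha:\alpha<\mu\rangle$ is a sequence of tuples $z_\alpha:J\to S_\alpha$. The \emph{index set} $J\in H_\mu$ is nonempty and satisfies $2^{|J|+\rho}<\delta$. The cardinal $\delta$ is the \emph{degree} of $\ell$. A \emph{strengthening} of $\ell$ is a label $(\delta,r',z)$ with $r'\le r$.

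The label $\ell$ \emph{secures} a set $a\in[S]^{\le\lambda}$ if
\[ r\Vdash\{\alpha<\mu: z_\alpha\text{ avoids }a\}\in\dot U_\delta. \]
Let $\Perm(\ell)$ be the family of sets which are secured by some strengthening of $\ell$.
\end{definition}

If $\ell'$ strengthens $\ell$, then $\Perm(\ell')\subseteq\Perm(\ell)$, and $\ell'$ secures everything that $\ell$ secures. By (R2), if a label of degree $\delta$ secures each of fewer than $\delta$ sets, then it secures their union. For nonempty $I\subseteq J$, let $\ell\res I$ be the label obtained by restricting each $z_\alpha$ to $I$.

A \textit{challenge} to $\ell$ is a triple $(\ell',a,\varepsilon)$, where $\ell'$ strengthens $\ell$, the label $\ell'$ secures $a$, and $\varepsilon<\lambda$. An \textit{answer} to this challenge is a label $\ell^*$ of degree at least $\varepsilon$ such that
\[ a\in\Perm(\ell^*)\subseteq\Perm(\ell'). \]
Let $\cG_0$ be the set of all labels. Let $\cG_{\zeta+1}$ be the set of $\ell\in\cG_\zeta$ such that every challenge to $\ell$ has an answer in $\cG_\zeta$, and take intersections at limits. A label is \textit{good} if it is in every $\cG_\zeta$. Otherwise it is \textit{bad}, and its \textit{rank} is the $\zeta$ for which it lies in $\cG_\zeta\setminus\cG_{\zeta+1}$. The sequence is eventually constant, so every challenge to a good label has a good answer. A \textit{promise} is a family of the form $\Perm(\ell)$, where $\ell$ is good.

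\begin{theorem}\label{exists}
There is a good label, and so there is a promise.
\end{theorem}

The proof uses the following lemma. Call a label $\ell$ \textit{settled} if either it is good, or it is bad and there is a challenge of the form $(\ell,a,\varepsilon)$ all of whose answers are bad and have smaller rank than $\ell$.

\begin{lemma}\label{basic}
1. Every strengthening of a good label is good.\\
2. If $X$ is a promise, $a\in X$, and $\delta\in\Delta$, then there is a good label $\ell$ of degree at least $\delta$ which secures $a$ and has $\Perm(\ell)\subseteq X$.\\
3. For fixed $\delta$ and $z$, the set of $r$ for which $(\delta,r,z)$ is settled is open and dense in $\RR_\delta$.
\end{lemma}

\begin{proof}
1. A challenge to a strengthening of $\ell$ is a challenge to $\ell$. So, by induction, each $\cG_\zeta$ is closed under strengthening.

2. Let $X=\Perm(\ell_0)$ with $\ell_0$ good, and let $\ell'$ be a strengthening of $\ell_0$ which secures $a$. Take a good answer to $(\ell',a,\delta)$, and strengthen it so that it secures $a$.

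3. For good labels, use statement 1. Suppose $\ell$ has rank $\zeta$. Then some challenge $(\ell',a,\varepsilon)$ to $\ell$ has no answer in $\cG_\zeta$, and if $\ell$ is settled we may take $\ell'=\ell$. Let $\ell''$ be any strengthening of $\ell'$. Then $\ell''\in\cG_\zeta$, and every answer to $(\ell'',a,\varepsilon)$ is an answer to $(\ell',a,\varepsilon)$. Thus $\ell''$ has rank $\zeta$ and is settled. This gives both density and openness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exists}]
The natural way to answer a challenge is to list, on each of many levels, all of the tuples on which the ultrafilter might concentrate. The list has size less than $\lambda$ only after the index set has been cut down, and later answers require further cuts. We will build $\rho$ many labels first, and use the games to make all of the cuts at once.

\medskip
\textit{Preparing a label.} Let $\ell=(\delta,r,z)$ have index set $J$, and let $\varphi:J\to\rho$. Call $(\ell,\varphi)$ \textit{prepared} if
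\begin{enumerate}
\item[(a)] $\ell\res I$ is settled for every nonempty $I\subseteq J$, and
\item[(b)] $r$ forces that, for unboundedly many $\gamma<\mu$, the ultrafilter $\dot U_\delta$ contains
\[ B_\gamma=\{\alpha\in[\gamma,\mu): \ind(z_\alpha(j)|\gamma)<\lambda_{\varphi(j)}\text{ for all }j\in J\}. \]
\end{enumerate}
Every label has a strengthening which is prepared with some $\varphi$. Since $2^{|J|}<\delta$, we get (a) from Lemma \ref{basic} and (R1). For (b), there are fewer than $\delta$ functions $\varphi$, and for each $\gamma$ the corresponding sets $B_\gamma$ cover $[\gamma,\mu)$. So one of them is in the generic ultrafilter. By (R1), the cofinality of $\mu$ is at least $\delta$ in the extension by $\RR_\delta$. Thus a single $\varphi$ works for unboundedly many $\gamma$, and we strengthen the condition to decide such a $\varphi$.

\medskip
\textit{Finding answers.} Suppose $(\ell,\varphi)$ is prepared. For each nonempty $I\subseteq J$ such that $\ell\res I$ is bad, fix a challenge $(\ell\res I,a_I,\varepsilon_I)$ witnessing that it is settled. If $\ell\res I$ is good, let $a_I=\emptyset$. Fix $n\in\ran\varphi$, and let $J^n=\varphi^{-1}\{n\}$.

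By (b), for unboundedly many $\gamma$ we can choose $r_\gamma\le r$ forcing $B_\gamma\in\dot U_\delta$. For such a $\gamma$, consider the tuples $x:J^n\to S_\gamma$ such that $\ind\circ\, x$ takes its values below $\lambda_n$, and $x\res I$ avoids $a_I$ for every nonempty $I\subseteq J^n$. Let $N_\gamma$ be the set of the functions $\ind\circ\, x$ for these tuples. For $i\in N_\gamma$, let $x_{\gamma,i}$ be the unique tuple which gives $i$. For $\alpha\ge\gamma$, define
\[ h_\gamma(\alpha)=\langle\ind(z_\alpha(j)|\gamma):j\in J^n\rangle \]
whenever the right side is in $N_\gamma$. Each $\ell\res I$ secures $a_I$, and there are fewer than $\delta$ sets $I$, so $r_\gamma$ forces $\dom h_\gamma\in\dot U_\delta$. Let $\cK_\gamma$ be the family given by (R3) for $r_\gamma$ and $h_\gamma$. Its members are nonempty.

Since $\lambda$ is a strong limit, there are fewer than $\lambda$ possibilities for the pair $(N_\gamma,\cK_\gamma)$. So this pair has a constant value $(N,\cK)$ on an unbounded set $\Gamma\subseteq\mu$. For $\alpha<\mu$, let $\gamma(\alpha)=\min(\Gamma\setminus\alpha)$, and define $z'_\alpha:J^n\times N\to S_\alpha$ by
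\[ z'_\alpha(j,i)=x_{\gamma(\alpha),i}(j)|\alpha. \]
Let $\ell'$ be any label whose sequence of tuples is $z'$. I claim that for all nonempty $I\subseteq J^n$ and all $K\in\cK$,
\begin{equation}\label{answer}
a_I\in\Perm(\ell'\res(I\times K))\subseteq\Perm(\ell\res I).
\end{equation}
The membership holds because every $z'_\alpha\res(I\times K)$ avoids $a_I$. For the inclusion, let $a\in\Perm(\ell'\res(I\times K))$. There is an $\alpha$, above the heights of all elements of $a$, such that $z'_\alpha\res(I\times K)$ avoids $a$. Let $\gamma=\gamma(\alpha)$. If $h_\gamma(\beta)=i\in K$ and $j\in I$, then $z_\beta(j)|\alpha=z'_\alpha(j,i)$, and so $z_\beta(j)$ avoids $a$. Since $K\in\cK_\gamma$, some extension of $r_\gamma$ forces $h_\gamma^{-1}[K]\in\dot U_\delta$. This extension gives a strengthening of $\ell\res I$ which secures $a$, proving (\ref{answer}).

\medskip
\textit{A family of labels.} We define prepared pairs $(\ell_v,\varphi_v)$, with degrees $\delta_v$ and index sets $J_v$, for the members $v$ of a set $\Sigma$ of finite sequences. For the empty sequence, take any prepared pair whose index set is a singleton. Given $v$, put $u=v^\frown\langle(n,m)\rangle$ into $\Sigma$ for each $n\in\ran\varphi_v$ and $m<\rho$. Apply the construction above to $(\ell_v,\varphi_v)$ and $n$, getting $N_u$, $\cK_u$ and $z'$. Let $(\ell_u,\varphi_u)$ be a prepared pair whose sequence of tuples is $z'$ and whose degree is at least $\lambda_m$. Thus $J_u=J_v^n\times N_u$. Fix a winning strategy for Choose in $G(N_u,\cK_u,\delta_v)$, which we call the game at $u$. The set $\Sigma$ has size $\rho$.

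\medskip
\textit{Making the cuts.} Enumerate $\Sigma$ in order type $\rho$, and play all of these games together, with one round for each $s\in\Sigma$. Choose always follows her strategies. In the round for $s$, we define functions $\psi_u:J_u\to\rho$ for the initial segments $u$ of $s$, from longest to shortest, beginning with $\psi_s=\varphi_s$.

Suppose $\psi_u$ is defined, where $u=v^\frown\langle(n,m)\rangle$. In the game at $u$, Cut partitions $N_u$ according to the function $\psi_u(\cdot,i):J_v^n\to\rho$. This is legal, since $2^{|J_v|+\rho}<\delta_v$. The chosen piece determines one function on $J_v^n$. Extend it by the value $0$ to get $\psi_v$. In the games at all other members of $\Sigma$, Cut plays the partition with one piece during this round.

At the end, let $K_u\in\cK_u$ be the intersection of the pieces chosen in the game at $u$. Define
\[ I_\emptyset=J_\emptyset,\qquad I_u=(I_v\cap J_v^n)\times K_u\quad\text{for }u=v^\frown\langle(n,m)\rangle. \]
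In the round for $s$, we have $\psi_u(j,i)=\psi_v(j)$ and $j\in I_v$ whenever $(j,i)\in I_u$. Since $I_\emptyset$ is a singleton, it follows that $\varphi_s$ is constant on $I_s$. This holds for every $s\in\Sigma$.

\medskip
\textit{The first label is good.} Suppose that $\ell_\emptyset$ is bad. Among the $v$ for which $I_v\neq\emptyset$ and $\ell_v\res I_v$ is bad, take one for which this label has least rank. Let $(\ell_v\res I_v,a,\varepsilon)$ be the challenge that we fixed for it. Let $n$ be the value of $\varphi_v$ on $I_v$, choose $m$ with $\lambda_m\ge\varepsilon$, and let $u=v^\frown\langle(n,m)\rangle$. Then $I_u=I_v\times K_u$ is nonempty. By (\ref{answer}), the label $\ell_u\res I_u$ answers the challenge. So it is bad and has smaller rank, which is a contradiction.
\end{proof}

The last lemma of this section shows that promises leave room for an antichain to grow. It uses Kurepa's theorem that a tree of regular height $\mu$, whose levels all have size less than some fixed cardinal below $\mu$, has a cofinal branch [Kanamori, \S7].

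\begin{lemma}\label{grow}
Suppose that $\Psi$ is a nonempty set of at most $\lambda$ promises, and that $a$ is an antichain belonging to all of them. Then there are nodes $t$ of arbitrarily large height such that $a\cup\{t\}$ is an antichain belonging to all of them.
\end{lemma}

\begin{proof}
Fix $X\in\Psi$. Let $\ell=(\delta,r,z)$ be a label, with index set $J$, which secures $a$ and has $\Perm(\ell)\subseteq X$. Let $T$ be the set of nodes $t$ such that
\[ r\Vdash\{\alpha: z_\alpha\text{ does not avoid }\{t\}\}\in\dot U_\delta. \]
This set is closed downward in $S$. Let $\nu=(|J|+\omega)^+$, so that $\nu<\delta$. If $T$ had $\nu$ nodes on one level, then by (R2) a single tuple $z_\alpha$ would have an entry above each of them, which is impossible. Since $S$ has no cofinal branch, Kurepa's theorem shows that $T$ has height less than $\mu$. If $t\notin T$, then some strengthening of $\ell$ secures $\{t\}$, and so $a\cup\{t\}\in X$.

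As $|\Psi|\le\lambda$, every sufficiently high $t$ has $a\cup\{t\}\in\bigcap\Psi$. Since some label secures $a$, there are arbitrarily high nodes which avoid $a$. Any such node, if it is high enough, is as required.
\end{proof}

\section{\textbf{The iteration}}

In this section we prove Theorem \ref{general}, so assume its hypotheses. We define forcings $\PP_\xi$ by recursion on $\xi$, for $1\le\xi\le\mu^+$. At each stage $\eta$ with $1\le\eta<\mu^+$, we also choose a $\PP_\eta$-name $\dot S_\eta$ for a $\mu$-Aronszajn tree with underlying set $\mu$, and a $\PP_\eta$-name for a system of measures. Labels and promises at stage $\eta$ always refer to these, and are computed in the extension by $\PP_\eta$.

\begin{definition}
A condition in $\PP_\xi$ is a triple $p=(s,a,\Psi)$ such that:
\begin{enumerate}
\item $s=\langle\cC_\alpha:\alpha\le\gamma\rangle$ satisfies (W1) and (W2), where $\gamma<\mu$ is the \emph{height} of $p$.
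\item $a\subseteq[1,\xi)\times\mu$ has size at most $\lambda$. Write $a_\eta=\{t:(\eta,t)\in a\}$.
\item $\Psi$ is a set of at most $\lambda$ pairs $(\eta,\dot X)$, called \emph{tasks}, where $1\le\eta<\xi$ and $\dot X$ is a nice $\PP_\eta$-name for a subset of $([\mu]^{\le\lambda})^V$. Write $\Psi_\eta=\{\dot X:(\eta,\dot X)\in\Psi\}$. If $a_\eta\ne\emptyset$, then $\Psi_\eta\ne\emptyset$.
\item For $1\le\eta<\xi$, let $p\res\eta$ be the result of deleting from $a$ and $\Psi$ all pairs whose first entry is at least $\eta$. Then $p\res\eta$ is in $\PP_\eta$, and it forces that $a_\eta$ is an antichain of $\dot S_\eta$ and that every $\dot X\in\Psi_\eta$ is a promise containing $a_\eta$.
\end{enumerate}
We let $q\le p$ if $\gamma^q\ge\gamma^p$, if $\cC^q_\alpha=\cC^p_\alpha$ for all $\alpha<\gamma^p$, and if
\[ \cC^q_{\gamma^p}\supseteq\cC^p_{\gamma^p},\qquad a^q\supseteq a^p,\qquad \Psi^q\supseteq\Psi^p. \]
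The \emph{working part} of $p$ is $w(p)=(s^p\res\gamma^p,a^p)$.
\end{definition}

So the working part leaves out the tasks and the top level of $s$. Unions and inclusions of working parts are taken coordinatewise. If $q\in\PP_\eta$ extends $p\res\eta$, then $q\wedge p=(s^q,a^q\cup a^p,\Psi^q\cup\Psi^p)$ is a condition below $p$ whose restriction to $\eta$ is $q$. Thus $\PP_\eta$ is a complete suborder of $\PP_\xi$.

The system of measures at stage $\eta$ comes from closed forcings in $V$. For each $\delta\in\Delta$ we will choose a forcing $\EE_{\eta,\delta}$, a map $\pi:\EE_{\eta,\delta}\to\PP_\eta$, and an $\EE_{\eta,\delta}$-name $\dot U_\delta$, with these properties.
\begin{enumerate}
\item[(E1)] The map $\pi$ is a projection. That is, it preserves the order and the top condition, and whenever $q\le\pi(e)$ there is $e'\le e$ with $\pi(e')\le q$.
\item[(E2)] Every descending sequence $\langle e_i:i<\tau\rangle$ of limit length $\tau<\delta$ has a lower bound $e$ with $w(\pi(e))=\bigcup_{i<\tau}w(\pi(e_i))$.
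\item[(E3)] It is forced that $\dot U_\delta$ is a $\delta$-measure over $V[G_\eta]$, where $G_\eta\subseteq\PP_\eta$ is generated by the image of the generic filter.
\end{enumerate}
In $V[G_\eta]$, let $\RR_\delta=\pi^{-1}[G_\eta]$. We use the standard facts about projections [Cummings]. A filter is $V[G_\eta]$-generic for $\RR_\delta$ exactly when it is $V$-generic for $\EE_{\eta,\delta}$ and its image generates $G_\eta$. So $\dot U_\delta$ may be read as an $\RR_\delta$-name. Also, if $p\in G_\eta$, then the conditions $e$ with $\pi(e)\le p$ are dense in $\RR_\delta$.

\begin{lemma}\label{system}
If $\PP_\eta$ adds no $\lambda$-sequences of ordinals and (E1)--(E3) hold, then the forcings $\RR_\delta$ and the names $\dot U_\delta$ form a system of measures in $V[G_\eta]$.
\end{lemma}

\begin{proof}
Property (R2) is (E3). For (R1), suppose we are given $r\in\RR_\delta$ and fewer than $\delta$ open dense sets. Let $H\subseteq\RR_\delta$ be generic with $r\in H$, and pick an element of $H$ from each of the sets. Since $\EE_{\eta,\delta}$ is $\delta$-closed, this sequence is in $V$ and has a lower bound in $H$ below $r$. That lower bound is in all of the sets.

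For (R3), let $r$, $h$, $N$ and $\cK$ be given. We may assume that $N$ is an ordinal below $\lambda$. Since $2^{|N|}<\lambda$, the family $\cK$ is in $V$. Take a name $\dot h$ and a condition $p\le\pi(r)$ forcing that $r$ and $\dot h$ satisfy the hypothesis of (R3) and that the resulting family is $\cK$. Take $e\le r$ with $\pi(e)\le p$.

In $V$, Choose builds a descending sequence in $\EE_{\eta,\delta}$ below $e$. Given a partition, she extends her condition so that it forces $\dot h^{-1}[K']\in\dot U_\delta$ for a particular piece $K'$, and picks that piece. Since $\rho<\delta$, she can pass the limit rounds, and there is a lower bound $e'$ at the end. It forces $\dot h^{-1}[K]\in\dot U_\delta$, where $K$ is the intersection of her pieces. Now $\pi(e')$ forces that $e'$ is an extension of $r$ in $\RR_\delta$, and $\pi(e')\le p$. Thus $K\in\cK$. All plays of the game in $V[G_\eta]$ belong to $V$, so the strategy still wins there.
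\end{proof}

To get through limit stages, we attach guides to a condition. There is a closed set for the square sequence, and there are labels for the tasks. Below, the names $\dot z$ at stage $\eta$ come from a fixed set which contains, up to forced equality, every $\PP_\eta$-name for an element of $H_{\mu^+}$.

\begin{definition}
Let $\delta\in\Delta$. A $\delta$-\emph{guided condition} for $\PP_\xi$ is a triple $(p,c,f)$ such that:
\begin{enumerate}
\item $p\in\PP_\xi$, and $c$ is a closed subset of $\gamma^p+1$ of order type less than $\delta$, with $c\cap\alpha\in\cC^p_\alpha$ for every limit point $\alpha$ of $c$.
\item $f$ is a function on a subset of $\Psi^p$. Each value $f(\eta,\dot X)$ is a triple $(\varepsilon,e,\dot z)$, where $\delta\le\varepsilon\in\Delta$, $e\in\EE_{\eta,\varepsilon}$, and $p\res\eta\le\pi(e)$. For some $\dot Y\in\Psi^p_\eta$, the condition $p\res\eta$ forces that $(\varepsilon,e,\dot z)$ is a good label and that
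\[ \dot Y=\Perm(\varepsilon,e,\dot z)\subseteq\dot X. \]
\end{enumerate}
We write $(p',c',f')<(p,c,f)$ if $p'\le p$, the set $c'$ end-extends $c$, $\max c'>\gamma^p$, and for every task $(\eta,\dot X)\in\Psi^p$ the following hold.
\begin{enumerate}
\item[(3)] The value $f'(\eta,\dot X)=(\varepsilon,e',\dot z)$ is defined, $\pi(e')\le p\res\eta$, and $p'\res\eta$ forces that this label secures $a^p_\eta$.
\item[(4)] If $f(\eta,\dot X)$ is defined, then it is $(\varepsilon,e,\dot z)$ for some $e\ge e'$.
\end{enumerate}
\end{definition}

This relation is transitive. Every $(p,\emptyset,\emptyset)$ is a guided condition, and a guided condition for $\PP_\eta$ is one for $\PP_\xi$ when $\eta<\xi$. If $(p,c,f)$ is guided and $q\le p$, then $(q,c,f)$ is guided, and anything strictly below it is strictly below $(p,c,f)$.

The next four lemmas are proved together by induction on $\xi$. So assume that they hold for all $\eta<\xi$, and that the objects at those stages have been chosen.

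\begin{lemma}\label{limit}
If $\langle(p_i,c_i,f_i):i<\tau\rangle$ is a strictly descending sequence of $\delta$-guided conditions for $\PP_\xi$, of limit length $\tau<\delta$, then it has a strict lower bound $(q,c,f)$ with $w(q)=\bigcup_{i<\tau}w(p_i)$.
\end{lemma}

\begin{proof}
The heights of the $p_i$ are strictly increasing. Let $\gamma$ be their supremum. The set $C=\bigcup_i c_i$ is a club in $\gamma$ of order type less than $\delta$.

Let $x=(\eta,\dot X)$ be a task of some $p_i$. For all sufficiently large $i$ we have $f_i(x)=(\varepsilon,e_i,\dot z)$, where $\varepsilon$ and $\dot z$ are fixed and the $e_i$ are descending. Since $\pi(e_{i+1})\le p_i\res\eta\le\pi(e_i)$, property (E2) gives a lower bound $e_x$ for the $e_i$ such that
\begin{equation}\label{same}
w(\pi(e_x))=\bigcup_{i<\tau}w(p_i\res\eta).
\end{equation}
In particular, $\pi(e_x)$ has height $\gamma$. Also $\pi(e_x)$ extends every $p_i\res\eta$, so it forces that $(\varepsilon,e_x,\dot z)$ strengthens the good labels $(\varepsilon,e_i,\dot z)$. Thus it forces that this label is good, that it secures every $a^{p_i}_\eta$ and hence their union, and that $\Perm(\varepsilon,e_x,\dot z)\subseteq\dot X$. Let $f(x)=(\varepsilon,e_x,\dot z)$, and let $\dot Y_x$ be a nice name which $\pi(e_x)$ forces to equal $\Perm(f(x))$.

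Define $q$ to have height $\gamma$ and working part $\bigcup_i w(p_i)$, with
\[ \cC^q_\gamma=\{C\}\cup\bigcup_x\cC_\gamma^{\pi(e_x)},\qquad
\Psi^q=\bigcup_i\Psi^{p_i}\cup\bigcup_x\Psi^{\pi(e_x)}\cup\{(\eta,\dot Y_x): x=(\eta,\dot X)\}. \]
Here $x$ ranges over the tasks of the $p_i$. Both sets have size at most $\lambda$. The sequence $s^q$ satisfies (W2) for $C$ by the definition of a guided condition, and for the other clubs on its top level by (\ref{same}). So $q\res1\in\PP_1$.

We check by induction on $\eta$ that $q\res\eta$ is a condition. Limit steps are immediate. If $q\res\eta$ is a condition, then it extends each $p_i\res\eta$, and it extends $\pi(e_x)\res\eta$ for each task $x$ at a stage $\ge\eta$. It forces that $a^q_\eta$ is an antichain, being an increasing union of antichains. For a task $x=(\eta,\dot X)$ of some $p_i$, we saw that $\pi(e_x)$ forces both $\dot X$ and $\dot Y_x$ to be promises containing $a^q_\eta$. Any other name in $\Psi^q_\eta$ belongs to $\Psi_\eta^{\pi(e_x)}$ for a task $x$ at a later stage. Then $\pi(e_x)\res\eta$ forces it to be a promise containing $a_\eta^{\pi(e_x)}$, and this set is $a^q_\eta$ by (\ref{same}).

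Thus $q\in\PP_\xi$. By construction, $(q,C\cup\{\gamma\},f)$ is a $\delta$-guided condition strictly below the whole sequence.
\end{proof}

Notice that each task may bring its own clubs to level $\gamma$. This is where we need to allow $\lambda$ many clubs on a level.

\begin{lemma}\label{decide}
Suppose that $p\in\PP_\xi$, that $A\subseteq[1,\xi)$ has size at most $\lambda$, and that $O_\eta\subseteq\PP_\eta$ is open and dense for each $\eta\in A$. Then there is $q\le p$ with $q\res\eta\in O_\eta$ for all $\eta\in A$.
\end{lemma}

\begin{proof}
For $1\le\zeta<\xi$, let $D_\zeta$ be the set of $q\in\PP_\zeta$ such that $q\res\eta\in O_\eta$ for all $\eta\le\zeta$ in $A$. By Lemma \ref{stage} for $\zeta$, this set is open and dense. If $A\subseteq\zeta+1$ for some such $\zeta$, take $q\le p\res\zeta$ in $D_\zeta$ and use $q\wedge p$.

Otherwise, apart from the trivial case $\xi=1$, the ordinal $\xi$ is a limit with $\cof(\xi)<\lambda$. Choose $\delta\in\Delta$ above $\cof(\xi)$, and an increasing sequence $\langle\xi_i:i<\cof(\xi)\rangle$ of nonzero ordinals cofinal in $\xi$. We build a strictly descending sequence of $\delta$-guided conditions $(q_i,c_i,f_i)$ for $\PP_{\xi_i}$, with $q_i\le p\res\xi_i$ and $q_i\in D_{\xi_i}$.

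At step $i$ we begin with a guided condition $(q,c,f)$. If $i=0$, this is $(p\res1,\emptyset,\emptyset)$. At a successor it is the previous term. At a limit it is given by Lemma \ref{limit} for $\zeta=\sup_{k<i}\xi_k$, and then $q\le p\res\zeta$. Extend $q\wedge(p\res\xi_i)$ to a condition $q'\in D_{\xi_i}$. By Lemma \ref{extend} for $\xi_i$, there is $(q_i,c_i,f_i)<(q',c,f)$. At the end, Lemma \ref{limit} for $\xi$ gives the required condition.
\end{proof}

\begin{lemma}\label{extend}
Every $\delta$-guided condition $(p,c,f)$ for $\PP_\xi$ has one strictly below it.
\end{lemma}

\begin{proof}
Let $x=(\eta,\dot X)$ be a task of $p$, and work in $V[G_\eta]$ with $p\res\eta\in G_\eta$. We find a good label $\ell_x$ of degree at least $\delta$ which secures $a^p_\eta$ and has $\Perm(\ell_x)\subseteq X$. If $x\notin\dom f$, use Lemma \ref{basic}. If $x\in\dom f$, then $\Perm(f(x))$ is named in $\Psi^p_\eta$, so it contains $a^p_\eta$, and we take $\ell_x$ to be a strengthening of $f(x)$. In either case, strengthen further so that the condition $e$ of $\ell_x$ satisfies $\pi(e)\le p\res\eta$.

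Back in $V$, let $(\dot\varepsilon_x,\dot e_x,\dot z_x)$ be names which $p\res\eta$ forces to give such a label, keeping the old $\varepsilon$ and $\dot z$ when $x\in\dom f$. Let $\dot Y_x$ be a nice name for $\Perm(\ell_x)$. Form $p^+\le p$ by adding all of the tasks $(\eta,\dot Y_x)$ and raising the height to $\gamma^p+1$. This is a condition, since each $\dot Y_x$ is forced to contain $a^p_\eta$.

Consider the conditions $q\le p\res\eta$ in $\PP_\eta$ which, for every task $x$ of $p$ at stage $\eta$, decide $\dot\varepsilon_x$ and $\dot e_x$ to be some $\varepsilon_x$ and $e_x$ with $q\le\pi(e_x)$. By Lemma \ref{stage} for $\eta$, they form an open set which is dense below $p\res\eta$. Add to this set the conditions incompatible with $p\res\eta$, and call the result $O_\eta$. Lemma \ref{decide} gives $p'\le p^+$ with $p'\res\eta\in O_\eta$ whenever $\Psi^p_\eta\ne\emptyset$. Use the decided values to define $f'(x)=(\varepsilon_x,e_x,\dot z_x)$ for $x\in\Psi^p$. Then $(p',c\cup\{\gamma^p+1\},f')$ is a $\delta$-guided condition strictly below $(p,c,f)$.
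\end{proof}

\begin{lemma}\label{stage}
1. The intersection of $\lambda$ many open dense subsets of $\PP_\xi$ is dense.\\
2. The forcing $\PP_\xi$ adds a $\square^*_\lambda$-sequence.\\
3. For each $\delta\in\Delta$ there are $\EE_{\xi,\delta}$, $\pi$ and $\dot U_\delta$ satisfying (E1)--(E3).
\end{lemma}

\begin{proof}
1. By Lemmas \ref{limit} and \ref{extend}, below any condition we can meet fewer than $\delta$ open dense sets along a strictly descending sequence of $\delta$-guided conditions, and then take a lower bound. So the intersection of fewer than $\lambda$ open dense sets is dense. A family of size $\lambda$ is a union of $\rho$ smaller families, and the statement follows.

2. By induction on $\beta<\mu$, the conditions of height at least $\beta$ are dense. At successors we add an empty level, and at limits we use statement 1. Statement 1 also shows that $\mu$ is still $\lambda^+$ in the extension. Take $\cC_\alpha$ from any condition in the generic filter of height greater than $\alpha$.

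3. Let $\kappa\ge\delta$ witness that $\lambda$ is resilient for $\delta$. Let $\TT$ consist of the empty sequence together with the strictly descending sequences of $\kappa$-guided conditions for $\PP_\xi$ whose length is a successor ordinal below $\kappa$. Order $\TT$ by end-extension. Directed subsets of $\TT$ are chains, so by Lemma \ref{limit} it is $\kappa$-directed closed. Let $\pi(t)$ be the $\PP_\xi$-condition in the last term of $t$, or the top condition if $t$ is empty. By Lemma \ref{extend}, this map is a projection.

Let $\dot{\mathbb C}$ be a $\TT$-name for a $\delta$-closed forcing which adds a $\delta$-measure over the extension by $\TT$. Let $\EE_{\xi,\delta}=\TT*\dot{\mathbb C}$, with $\pi(t,\dot b)=\pi(t)$, and let $\dot U_\delta$ name the restriction of this measure to $V[G_\xi]$. Then (E1) and (E3) hold.

For (E2), take a descending sequence $(t_i,\dot b_i)$ of limit length less than $\delta$. If the $t_i$ are eventually constant, let $t$ be their final value. Otherwise, let $t$ be their union followed by the lower bound from Lemma \ref{limit}. In both cases $w(\pi(t))=\bigcup_i w(\pi(t_i))$, and there is a name $\dot b$ which $t$ forces to be below every $\dot b_i$.
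\end{proof}

This completes the induction. Lemma \ref{system} supplies the system of measures at stage $\xi$. Since $\square^*_\lambda$ holds in $V[G_\xi]$, there is at least one $\mu$-Aronszajn tree to serve as $S_\xi$. It remains to choose the trees.

\begin{proof}[Proof of Theorem \ref{general}]
First, each $\PP_\xi$ has the $\mu^+$-chain condition, however the trees are chosen. The \textit{support} of $p$ is the set of $\eta$ with $\Psi^p_\eta\ne\emptyset$. Suppose we are given $\mu^+$ conditions. Since $\mu^\lambda=\mu$, we may thin out so that their supports form a $\Delta$-system, they have the same $s$, and they have the same $a_\eta$ for each $\eta$ in the root. For any two of them, $p$ and $q$, an induction on stages shows that $(s,a^p\cup a^q,\Psi^p\cup\Psi^q)$ is a common extension. Since $(\mu^+)^\mu=\mu^+$, counting nice names now shows by induction that $|\PP_\xi|\le\mu^+$.

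So we may use the usual bookkeeping to ensure that every nice $\PP_\zeta$-name for a relation on $\mu$, for $\zeta<\mu^+$, is presented at some stage $\eta\ge\zeta$. Let $\dot S_\eta$ name the presented relation if this is a $\mu$-Aronszajn tree in $V[G_\eta]$, and some $\mu$-Aronszajn tree on $\mu$ otherwise. Let $G\subseteq\PP_{\mu^+}$ be $V$-generic. By Lemma \ref{stage}, no $\lambda$-sequences of ordinals are added, and $\square^*_\lambda$ holds in $V[G]$. Together with the chain condition, this shows that all cardinals and cofinalities are preserved.

For each $\eta$, the set $A_\eta=\bigcup_{p\in G}a^p_\eta$ is an antichain of $S_\eta$. To see that it has size $\mu$, let $p$ be a condition and let $\beta<\mu$. If $\Psi^p_\eta=\emptyset$, then $a^p_\eta=\emptyset$, and by Theorem \ref{exists} we can add a name for a promise at stage $\eta$. So assume $\Psi^p_\eta\ne\emptyset$. By Lemma \ref{grow} in the extension by $\PP_\eta$, there are $q\le p\res\eta$ and $t<\mu$ such that $q$ forces that $t$ has height above $\beta$, and that $a^p_\eta\cup\{t\}$ is an antichain belonging to every promise named in $\Psi^p_\eta$. Adding $(\eta,t)$ to $q\wedge p$ gives a condition below $p$. Thus $A_\eta$ has nodes of arbitrarily large height.

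Finally, let $S\in V[G]$ be a $\mu$-Aronszajn tree with underlying set $\mu$. By the chain condition, $S$ has a nice $\PP_\zeta$-name for some $\zeta<\mu^+$. This name is presented at a stage $\eta\ge\zeta$. The tree $S$ is Aronszajn in $V[G_\eta]$, so $S=S_\eta$. Thus $A_\eta$ shows that $S$ is not Souslin.
\end{proof}

\section{\textbf{Supercompact cardinals}}

This section gives two ways to find a resilient cardinal. A supercompact cardinal $\kappa$ is \textit{indestructible} if it remains supercompact after every $\kappa$-directed closed forcing [Laver].

\begin{corollary}
If $\lambda$ is a singular limit of indestructible supercompact cardinals, $2^\lambda=\lambda^+$, and $2^{\lambda^+}=\lambda^{++}$, then there is a forcing extension with the same cofinalities and the same $\lambda$-sequences of ordinals, where there is a special $\lambda^+$-Aronszajn tree but no $\lambda^+$-Souslin tree.
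\end{corollary}

\begin{proof}
Given $\delta\in\Delta$, take an indestructible $\kappa$ with $\delta<\kappa<\lambda$. After $\kappa$-directed closed forcing, $\kappa$ is supercompact and $\cof(\mu)\ge\kappa$. So the tail filter on $\mu$ extends to a $\kappa$-complete ultrafilter, and no further forcing is needed. Thus $\lambda$ is resilient, and Theorem \ref{general} applies.
\end{proof}

For $\aleph_\omega$ we use the absorption property of the L\'evy collapse [Magidor], [Cummings, \S14]. If $\delta$ is regular, $\delta<\kappa<\nu$, the cardinal $\nu$ is inaccessible, and $\HH$ is $\delta$-closed of size less than $\nu$, then $\HH\times\Col(\delta,[\kappa,\nu))$ is forcing equivalent to $\Col(\delta,[\kappa,\nu))$. The lifting argument below is standard, and I include it to get the exact property that we need.

\begin{proof}[Proof of Theorem \ref{main}]
By [Menas], we may assume that the GCH holds and that $\kappa_1<\kappa_2<\cdots$ are supercompact. Let $\kappa_0=\omega$ and $\lambda=\sup_n\kappa_n$. Let $L$ be generic for the full support iteration of the collapses $\Col(\kappa_n,{<}\kappa_{n+1})$, for $n<\omega$. In $V[L]$ we have $\kappa_n=\aleph_n$, the cardinal $\mu=(\lambda^+)^V$ is $\aleph_{\omega+1}$, and the GCH holds [Magidor]. We show that $\lambda$ is resilient in $V[L]$.

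Let $\delta=\kappa_n$, where $n\ge1$, and let $\kappa=\kappa_{n+1}$. Let $V_1$ be the extension by the collapses which come before $\Col(\delta,{<}\kappa)$. This forcing is small, so $\kappa$ is supercompact in $V_1$. Let $g$ be the generic filter for $\Col(\delta,{<}\kappa)$. Suppose $\TT\in V[L]$ is $\kappa$-directed closed. In $V_1[g]$, let $\HH$ be the rest of the iteration followed by $\dot{\TT}$, where the name is chosen so that $\HH$ is $\kappa$-directed closed. Any extension of $V[L]$ by $\TT$ has the form $V_1[g][H]$, with $H\subseteq\HH$ generic.

In $V_1$, take a $\theta$-supercompactness embedding $j:V_1\to M$ with critical point $\kappa$ and $j(\kappa)>\theta$. Here $\theta>\mu$ is large enough that $\HH$ has size at most $\theta$ and has a name in $M$. Force over $V_1[g][H]$ with the $\delta$-closed forcing $\Col(\delta,[\kappa,j(\kappa)))$, getting $K$. By absorption in $M[g]$, we have $M[g][H][K]=M[g^*]$ for an $M$-generic filter $g^*\subseteq\Col(\delta,{<}j(\kappa))$ extending $g$. So $j$ lifts to $j:V_1[g]\to M[g^*]$.

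The set $j''H$ belongs to $M[g^*]$, and there it is a directed subset of $j(\HH)$ of size less than $j(\kappa)$. Let $m$ be a lower bound for it. No sequences of ordinals of length less than $\delta$ have been added to $V_1$, so $M[g^*]$ is closed under sequences of length less than $\delta$ in $V_1[g][H][K]$. Thus $j(\HH)$ is $\delta$-closed in that model. Force with it below the master condition $m$, and lift $j$ to $V_1[g][H]$.

The ordinal $\sigma=\sup j''\mu$ is below $j(\mu)$, because $j''\mu\in M$ and $j(\mu)$ is a regular cardinal of $M$ above $\mu$. Let
\[ U=\{A\in P(\mu)\cap V_1[g][H]:\sigma\in j(A)\}. \]
This ultrafilter contains no bounded set. Since the critical point of $j$ is $\kappa>\delta$, it is a $\delta$-measure over $V_1[g][H]$. It was added by a two-step iteration of $\delta$-closed forcings. Thus $\aleph_\omega$ is resilient in $V[L]$.

Now apply Theorem \ref{general} over $V[L]$. In the extension, $\square^*_{\aleph_\omega}$ holds and there is no $\aleph_{\omega+1}$-Souslin tree. The GCH is preserved at $\lambda$ and below because no $\lambda$-sequences are added. It is preserved at $\mu$ and above because the forcing has size at most $\mu^+$ and the $\mu^+$-chain condition.
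\end{proof}

\medskip
\noindent Open Questions:

\medskip
\noindent 1. The square sequence above may have $\aleph_\omega$ many clubs on a level. Can Theorem \ref{main} hold with only countably many clubs on each level, or with at most $\aleph_n$ for a fixed $n$?\\
2. What is the consistency strength of the conclusion of Theorem \ref{main}?\\
3. Can the GCH hold while, for every singular $\lambda$, there is a special $\lambda^+$-Aronszajn tree and no $\lambda^+$-Souslin tree?

\section*{\textbf{References}}

{\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[Ben-David/Shelah] S. Ben-David and S. Shelah, Non-special Aronszajn trees on $\aleph_{\omega+1}$, \textit{Israel J. Math.} 53 (1986).

[Brodsky/Rinot] A. M. Brodsky and A. Rinot, A remark on Schimmerling's question, \textit{Order} 36 (2019).

[Carmody] E. Carmody, \textit{Force to change large cardinal strength}, Ph.D. dissertation, The City University of New York, 2015.

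[Cummings] J. Cummings, Iterated forcing and elementary embeddings, in \textit{Handbook of Set Theory}, Springer, 2010.

[Cummings/Foreman/Magidor] J. Cummings, M. Foreman and M. Magidor, Squares, scales and stationary reflection, \textit{J. Math. Log.} 1 (2001).

[Jensen] R. B. Jensen, The fine structure of the constructible hierarchy, \textit{Ann. Math. Logic} 4 (1972).

[Kanamori] A. Kanamori, \textit{The Higher Infinite}, second edition, Springer, 2003.

[Kunen] K. Kunen, Saturated ideals, \textit{J. Symbolic Logic} 43 (1978).

[Lambie-Hanson/L\"ucke] C. Lambie-Hanson and P. L\"ucke, Squares, ascent paths, and chain conditions, \textit{J. Symbolic Logic} 83 (2018), arXiv:1709.04537.

[Laver] R. Laver, Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing, \textit{Israel J. Math.} 29 (1978).

[Magidor] M. Magidor, Reflecting stationary sets, \textit{J. Symbolic Logic} 47 (1982).

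[Magidor/Shelah] M. Magidor and S. Shelah, The tree property at successors of singular cardinals, \textit{Arch. Math. Logic} 35 (1996).

[Menas] T. K. Menas, Consistency results concerning supercompactness, \textit{Trans. Amer. Math. Soc.} 223 (1976).

[Rinot] A. Rinot, Higher Souslin trees and the GCH, revisited, \textit{Adv. Math.} 311 (2017).

[Schimmerling] E. Schimmerling, A question about Suslin trees and the weak square hierarchy, \textit{Notre Dame J. Formal Logic} 46 (2005).

[Shelah] S. Shelah, \textit{Proper and Improper Forcing}, second edition, Springer, 1998.
\par}

\end{document}
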